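\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^n}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\aleq}{\lesssim}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\smallskip\noindent\underline{\textsc{Step #1.}}}

\title{Energy quantization and min-max for $W^{s,n/s}$-harmonic maps}
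\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the energy identity and the no-neck property for stationary
$W^{s,n/s}$-harmonic maps from $\Sp$ into any closed manifold, for all
$n\ge1$ and $s\in(0,1)$. We also show that the min-max width of every
nontrivial homotopy class is a finite sum of energies of such maps. The main
tool is a compensation estimate: a stationary map whose fractional
$\frac ns$-Laplacian is integrable lies in $W^{n/q,q}$ for some $q<\frac ns$.
For nonlocal systems with antisymmetric potentials, energy quantization holds
under stationarity and fails without it.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Rivi\`ere \cite{R07} discovered that the critical points of two-dimensional
conformally invariant energies solve a system $-\Delta u=\Omega\cdot\nabla u$
with antisymmetric $\Omega$, and that a $GL(N)$-gauge puts this system in
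divergence form. Laurain and Rivi\`ere \cite{LR14} used the gauge to quantize
the angular part of the energy. Together with the Pohozaev identity this gives
the \emph{energy identity}: along a sequence of critical points, all of the
energy goes into the weak limit and finitely many bubbles. For harmonic maps
this theory goes back to \cite{SU81,P96}, and its min-max version to
\cite{CM08}.

Da Lio, Mazowiecka and Schikorra \cite{DMS} constructed the corresponding gauge
for the nonlocal system
\begin{equation}\label{eq:system}
 \dv_{\frac12}(d_{\frac12}u)=\Omega\cdot d_{\frac12}u\quad\text{in }\R,
 \qquad \Omega_{ij}=-\Omega_{ji}\in L^2\big(\textstyle\bigwedge^1_{od}\R\big),
\end{equation}
and proposed concentration compactness and energy quantization as the next
question. We treat this question for \eqref{eq:system}, and also for the
conformally invariant Gagliardo energies of every order and in every dimension.

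Fix $n\ge1$, $s\in(0,1)$ and $p=\frac ns$. We work on the round sphere $\Sp$,
scaled to have diameter one, and set
\[
 \delta u(x,y)=u(x)-u(y),\qquad
 \dif\mu=\frac{\dif x\dif y}{|x-y|^{2n}},\qquad
 E(u)=[u]_{W^{s,p}}^p=\iint|\delta u|^p\dif\mu .
\]
The measure $\mu$ is invariant under M\"obius maps and stereographic
projection, so one may equally work on $\R^n$. The fractional $p$-Laplacian,
$\dv_s(|d_su|^{p-2}d_su)$ in the notation of \cite{DMS}, is
\[
 \cL u[\vp]=\iint|\delta u|^{p-2}\delta u\cdot\delta\vp\dif\mu .
\]
A map $u\in W^{s,p}(\Sp,\R^N)$ is \emph{stationary} if
$\frac{d}{dt}\big|_{t=0}E(u\circ\Phi_t)=0$ for the flow $\Phi_t$ of every smooth
vector field. Let $\cN\subset\R^N$ be a smooth closed connected manifold with
tangent projection $\Pi$. A map $u\in W^{s,p}(\Sp,\cN)$ is
\emph{$W^{s,p}$-harmonic} if $\cL u[\Pi(u)\vp]=0$ for all smooth $\vp$, or
equivalently for all $\vp\in W^{s,p}\cap L^\infty$.

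For $n=1$ and $s=\frac12$ the operator $\cL$ is linear and has a harmonic
extension. In that case quantization was studied by Da Lio \cite{DL15} and by
Da Lio, Laurain and Rivi\`ere \cite{DLLR}, and for harmonic maps with free
boundary in \cite{LP17,JLZ}. The free boundary min-max theory is in
\cite{LP19,LSZ}. For $p\ge2$, Mazowiecka and Schikorra \cite{MS20} developed the
theory of minimizers and found nontrivial $W^{s,p}$-harmonic spheres when
$\pi_n(\cN)\ne0$. They point to the lack of Pohozaev-type arguments as a main
obstacle when $p\ne2$. For the local $n$-energy, the energy identity for
regular critical points is due to Wang and Wei \cite{WW02}. Min-max existence
and the width identity for that energy were obtained recently by Martino,
Mazowiecka and Schikorra \cite{MMS} and by Di Matteo and Lamm \cite{DML}.

Our first result assumes no structure of the right-hand side.

\begin{theorem}\label{th:main}
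There are $q\in(n,p)$ and $C>0$, depending only on $n,s,N$, such that every
stationary $u\in W^{s,p}(\Sp,\R^N)$ with $\cL u\in L^1$ satisfies
\[
 [u]_{W^{s,p}}+[u]_{W^{n/q,q}}\le C\,\|\cL u\|_{L^1}^{\frac1{p-1}} .
\]
\end{theorem}

For $n=1$, $s=\frac12$, stationarity says that the harmonic extension of $u$ is
conformal, and the bound for $[u]_{W^{s,p}}$ is, up to the constant, the
isoperimetric inequality for minimal discs. The seminorm
$[u]^q_{W^{n/q,q}}=\iint|\delta u|^q\dif\mu$ is M\"obius invariant. It takes the
place of the $L^{2,1}$-norm in \cite{LR02,LR14}.

A \emph{bubble decomposition} of a sequence $u_k$ is an at most countable family
of nonconstant maps $\omega_j\in W^{s,p}$ and M\"obius maps $M^j_k$ of $\Sp$
such that $u_k\circ M_k^j\rightharpoonup\omega_j$ in $W^{s,p}$ modulo constants,
and $(M_k^i)^{-1}M_k^j$ leaves every compact set of the M\"obius group for
$i\ne j$. The weak limit of $u_k$, if nonconstant, is counted among the bubbles.

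\begin{theorem}\label{th:identity}
Let $u_k\in W^{s,p}(\Sp,\R^N)$ be stationary with
$\sup_k\|\cL u_k\|_{L^1}<\infty$. Then a subsequence has a bubble decomposition
with
\begin{equation}\label{eq:identity}
 \lim_{k\to\infty}E(u_k)=\sum_jE(\omega_j).
\end{equation}
\end{theorem}

In particular \eqref{eq:identity} holds for stationary solutions of
\eqref{eq:system} with $E(u_k)$ and $\|\Omega_k\|_{L^2}$ bounded. Antisymmetry
alone is not enough, see Proposition~\ref{pr:example}. For maps into a manifold
we obtain the full compactness statement.

\begin{theorem}\label{th:harmonic}
Stationary $W^{s,p}$-harmonic maps $\Sp\to\cN$ are H\"older continuous, and the
nonconstant ones have energy at least $\eps_1(n,s,\cN)>0$. If $u_k$ is a sequence
of such maps with bounded energy, then a subsequence has a finite bubble
decomposition into stationary $W^{s,p}$-harmonic maps
$\omega_j\colon\Sp\to\cN$. The identity \eqref{eq:identity} holds, and for
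suitable $c_k\in\R^N$
\begin{equation}\label{eq:noneck}
 u_k-\sum_j\omega_j\circ(M_k^j)^{-1}-c_k\longrightarrow0
 \quad\text{in }W^{s,p}\cap L^\infty .
\end{equation}
\end{theorem}

We turn to existence. Let $m\ge0$. A \emph{sweepout} is a continuous map
$F\colon\overline{B}{}^m\to C^0\cap W^{s,p}(\Sp,\cN)$ such that $F(\tau)$ is a
constant map whenever $|\tau|=1$. It induces a map $\mathbb S^{m+n}\to\cN$. The
\emph{width} of a free homotopy class $\mathfrak a$ of such maps is
\[
 W(\mathfrak a)=\inf_{F\text{ induces }\mathfrak a}\ \max_\tau E(F(\tau)).
\]

\begin{theorem}\label{th:minmax}
If $\mathfrak a$ is nontrivial, then there are nonconstant, H\"older continuous,
stationary $W^{s,p}$-harmonic maps $\omega_1,\dots,\omega_J\colon\Sp\to\cN$,
$J\ge1$, with
\[
 W(\mathfrak a)=E(\omega_1)+\dots+E(\omega_J).
\]
\end{theorem}

\begin{corollary}
If $\pi_i(\cN)\ne0$ for some $i\ge n$, then for every $s\in(0,1)$ there is a
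nonconstant H\"older continuous $W^{s,n/s}$-harmonic map $\Sp\to\cN$.
\end{corollary}

By Serre's theorem \cite{Se53}, the hypothesis holds for every $n$ if
$\dim\cN>0$ and $\pi_1(\cN)$ is finite.

Let us comment on stationarity. It holds for minimizers in a homotopy class and
for $C^1$ solutions. If $s\ge\frac12$ it holds for all continuous solutions
(Proposition~\ref{pr:stationary}); see \cite{DLR11,S15} for cases in which every
solution is known to be continuous. We do not know whether continuity implies
stationarity for all $s$, and we do not address the regularity of non-stationary
solutions.

The proofs use neither a gauge nor an extension. A weighted estimate, in the
spirit of the nonlinear commutators of \cite{IS94,S16}, bounds the energy by the
contribution of those balls that carry enough mass of $|\cL u|$. On most of these
balls the mass looks like a single atom, a fact related to a lemma of Benjamini
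and Schramm \cite{BS01}. There $u$ is close to $A+B\log|x-c|$, and stationarity
forces $B=0$. To pass stationarity to this limit we use vector fields that are
conformal wherever energy may concentrate, as in the concentration-cancellation
of DiPerna and Majda \cite{DM88}.

Theorem~\ref{th:main} is proved in Section~\ref{s:main},
Theorems~\ref{th:identity} and~\ref{th:harmonic} in Section~\ref{s:bubbling}, and
Theorem~\ref{th:minmax} in Section~\ref{s:minmax}.

\section{Preliminaries and useful tools}

Implicit constants depend on $n,s,N$, and also on $\cN$ and on an energy bound
$\Lambda$ when these are present. We write $p'=\frac p{p-1}$ and
$\langle t\rangle=\min\{t,1/t\}$. Balls $B(c,r)$ in $\Sp$ refer to the chordal
distance, and $A(r,R)=\{r<|x-c|<R\}$ when the center $c$ is understood.

For Theorem~\ref{th:minmax} we need the subcritical energies of \cite{MS20}. For
$0\le\beta<p-n$, define $E_\beta$ and $\cL_\beta$ by replacing $\mu$ with
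$\mu_\beta=|x-y|^{-\beta}\mu$, and let
\[
 e_\beta(u)(x)=\int\frac{|\delta u(x,y)|^p}{|x-y|^{2n+\beta}}\dif y,
 \qquad e=e_0 .
\]
Harmonic and stationary maps for $E_\beta$ are defined as before. A change of
variables shows that $u$ is stationary for $E_\beta$ if and only if
\begin{equation}\label{eq:stat}
 \iint|\delta u|^p\,\cS X\dif\mu_\beta
 =\beta\iint|\delta u|^p\,\frac{\delta X\cdot(x-y)}{|x-y|^2}\dif\mu_\beta
\end{equation}
for all smooth vector fields $X$, where
\[
 \cS X(x,y)=\dv X(x)+\dv X(y)-2n\frac{\delta X\cdot(x-y)}{|x-y|^2}.
\]
By dominated convergence \eqref{eq:stat} extends to Lipschitz fields. Since
$(\cS X)\mu$ is the Lie derivative of $\mu$, the function $\cS X$ transforms
naturally under M\"obius maps, is given by the same formula in stereographic
coordinates, and vanishes for Killing fields.

\begin{definition}
Let $\nu$ be a Borel measure on $\Sp$. We call $(u,\nu)$ a
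\emph{$\beta$-solution} if $E_\beta(u)\le1$, $\nu(\Sp)\le1$, $u$ is stationary
for $E_\beta$,
\begin{equation}\label{eq:nu}
 |\cL_\beta u[\vp]|\le\int|\vp|\dif\nu\quad\text{for all Lipschitz }\vp,
\end{equation}
and, in case $\beta>0$, also $e_\beta(u)\dif x\le\nu$.
\end{definition}

\begin{lemma}\label{la:tension}
If $u\colon\Sp\to\cN$ is harmonic for $E_\beta$, then
\[
 |\cL_\beta u[\vp]|\aleq\int|\Pi^\perp(u)\vp|\,e_\beta(u)\dif x
\]
for all bounded $\vp$ with $E_\beta(\vp)<\infty$. If moreover $u$ is stationary
and $E_\beta(u)\le\Lambda$, then $(c_1u,c_2e_\beta(u)\dif x)$ is a
$\beta$-solution, with $c_1,c_2>0$ depending only on $n,s,\cN,\Lambda$.
\end{lemma}
\begin{proof}
We have $\cL_\beta u[\vp]=\cL_\beta u[\Pi^\perp(u)\vp]$ and
$|\Pi^\perp(u(x))\delta u(x,y)|\aleq|\delta u(x,y)|^2$. This gives the estimate.
The second claim follows by homogeneity.
\end{proof}

For points $z=(x,r)$ and $z'=(x',r')$ of $\Sp\times(0,1]$ let
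\[
 D(z,z')=\frac{(r+r'+|x-x'|)^2}{rr'} .
\]
Then $D(z,z'')\le D(z,z')D(z',z'')$. To a pair $(x,y)$ we attach the point
$z_{xy}=(x,|x-y|)$. We measure oscillation by
\[
 \alpha_u(c,r)^p=|B(c,r)|^{-2}\int_{B(c,r)}\int_{B(c,r)}|\delta u|^p\dif x\dif y .
\]
For $j\ge0$, let $\cQ_j$ be the family of balls $Q=B(x_Q,r_Q)$ with
$r_Q=2^{-j}$, centered at a maximal $2^{-j}$-separated set. Sums over $Q$ run
over all generations $j$. We write $\kappa Q=B(x_Q,\kappa r_Q)$, identify $Q$
with the point $(x_Q,r_Q)$, and put
\[
 a_Q=\alpha_u(x_Q,8r_Q),\qquad b_Q=\min\{a_Q,\nu(2Q)^{\frac1{p-1}}\}.
\]
A positive function $w$ is a \emph{$\gamma$-weight} if
$w(z)\le D(z,z')^\gamma w(z')$ for all $z,z'$. For $\gamma\le1$, Fubini's theorem
and, for $n<q\le p$, H\"older's inequality give
\begin{equation}\label{eq:discrete}
 \iint w(z_{xy})|\delta u|^p\dif\mu\approx\sum_Qw(Q)a_Q^p,
 \qquad [u]^q_{W^{n/q,q}}\aleq\sum_Qa_Q^q .
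\end{equation}
Indeed, each pair $(x,y)$ can be assigned a ball $Q\ni x$ with
$r_Q/2<|x-y|\le r_Q$, and the pairs assigned to $Q$ carry energy $\aleq a_Q^p$.
Conversely, $x,y\in8Q$ forces $r_Q\ge|x-y|/16$, and the resulting series is
geometric.

\begin{lemma}[Weighted estimate]\label{la:weighted}
There is $0<\gamma<\min\{s,1-s,\frac{p'-1}2\}$ with the following property. If
$\beta\le\gamma$, $E_\beta(u)<\infty$ and \eqref{eq:nu} holds, then for every
$\gamma$-weight $w$
\[
 \sum_Qw(Q)a_Q^p\aleq\sum_Qw(Q)b_Q^p .
\]
\end{lemma}
\begin{proof}
By truncation we may assume that $w$ is bounded. Take partitions of unity
$(\chi_Q)_{Q\in\cQ_j}$ with $\chi_Q$ supported in $2Q$ and
$|\nabla\chi_Q|\aleq2^j$. Let $u_0$ be the mean of $u$, let
$u_j=\sum_{Q\in\cQ_j}\chi_Q\,(u)_Q$ for $j\ge1$, and let
$\Delta_Q=\chi_Q(u_{j+1}-u_j)$ for $Q\in\cQ_j$. Then
$\delta u=\sum_Q\delta\Delta_Q$ almost everywhere, and
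$|\Delta_Q|+r_Q|\nabla\Delta_Q|\aleq a_Q$.

Let $\eps=\frac12\min\{s,1-s\}$ and $D_Q=D(z_{xy},Q)$. For any $c_Q\ge0$ we claim
\begin{equation}\label{eq:synthesis}
 \Big\|\sum_Qc_QD_Q^\eps|\delta\Delta_Q|\Big\|_{L^p(\mu)}^p\aleq\sum_Qc_Q^pa_Q^p .
\end{equation}
Put $g_j=\sum_{\cQ_j}c_Qa_Q\mathbf 1_{2Q}$ and
$t_j^p=\sum_{\cQ_j}c_Q^pa_Q^p$, so that $\|g_j\|_{L^p}\aleq2^{-js}t_j$. On the
shell $|x-y|\approx2^{-i}$, generation $j$ contributes at most
$C2^{\eps|i-j|}\min\{1,2^{j-i}\}(g_j(x)+g_j(y))$. The $L^p(\mu)$-norm of this on
the shell is
\[
 \aleq2^{(i-j)s+\eps|i-j|}\min\{1,2^{j-i}\}\,t_j\le2^{-\eps|i-j|}t_j .
\]
Young's inequality gives \eqref{eq:synthesis}.

Let $\gamma\le\eps/4$, $F=|\delta u|^{p-2}\delta u$, $w=w(z_{xy})$ and
$I=\iint w|\delta u|^p\dif\mu$. Since $w^{1/p}\le D_Q^{\eps/2}w(Q)^{1/p}$,
H\"older's inequality and \eqref{eq:synthesis} give, for any family $\mathcal F$,
\begin{equation}\label{eq:family}
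 \sum_{Q\in\mathcal F}\iint w|F|D_Q^{\eps/2}|\delta\Delta_Q|\dif\mu
 \aleq I^{1/p'}\Big(\sum_{Q\in\mathcal F}w(Q)a_Q^p\Big)^{1/p}.
\end{equation}
In particular $I=\sum_Q\iint wF\cdot\delta\Delta_Q\dif\mu$, with absolute
convergence.

Call $Q$ light if $\nu(2Q)\le\gamma a_Q^{p-1}$, and heavy otherwise. The ratio
$\varrho_Q=w(Q)r_Q^\beta/(w|x-y|^\beta)$ lies between $D_Q^{-2\gamma}$ and
$D_Q^{2\gamma}$, so $|\varrho_Q-1|\aleq\gamma D_Q^{\eps/2}$. For light $Q$, by
\eqref{eq:nu},
\[
 \iint\varrho_QwF\cdot\delta\Delta_Q\dif\mu
 =w(Q)r_Q^\beta\,\cL_\beta u[\Delta_Q]\aleq\gamma\,w(Q)a_Q^p .
\]
We apply \eqref{eq:family} to the terms containing $\varrho_Q-1$ and to the heavy
balls. With \eqref{eq:discrete} we obtain
\[
 I\le C\gamma I+CI^{1/p'}\Big(\sum_{Q\text{ heavy}}w(Q)a_Q^p\Big)^{1/p},
\]
where $C$ does not depend on $\gamma$. Fix $\gamma$ so small that the first term
is absorbed. For heavy balls $a_Q\aleq b_Q$, and the claim follows.
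\end{proof}

From now on $\gamma$ is this number, and a \emph{weight} is a $\gamma$-weight.

Finally, let $\sigma_c\colon\R^n\to\Sp\setminus\{-c\}$ be an inverse
stereographic projection with $\sigma_c(0)=c$, so that
\[
 |\sigma_c(x)-\sigma_c(y)|=|x-y|\,(1+|x|^2)^{-1/2}(1+|y|^2)^{-1/2}.
\]
Fix $o\in\Sp$. For $z=(c,r)$ define the M\"obius map
$M_z=\sigma_c(r\,\sigma_o^{-1}(\cdot))$. The conformal factor of $M_z^{-1}$ at $x$
is
\[
 \frac r{r^2+(1-r^2)|x-c|^2}\approx\frac r{(r+|x-c|)^2}.
\]
These formulas give the following facts.
\begin{itemize}
\item[(M1)] $D(z,z_{xy})^{-1}\aleq|M_z^{-1}x-M_z^{-1}y|\le|x-y|/r$.
\item[(M2)] Let $K$ be a compact set of pairs of distinct points of
$\Sp\setminus\{-o\}$. Then $D(z,z_{xy})\le C_K$ for $(x,y)\in M_zK$, where $M_z$
acts on both entries.
\item[(M3)] If $D(z_k,z_k')\to\infty$, then $M_{z_k}^{-1}M_{z_k'}$ leaves every
compact set. Hence a subsequence converges almost everywhere to a constant.
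\item[(M4)] $\alpha_g(z)\aleq D(z,z')^s\inf_{a\in\R^N}\|g\circ M_{z'}-a\|_{L^p}$
for every $g$.
\end{itemize}

\section{Proof of Theorem~\ref{th:main}}\label{s:main}

The next proposition says that an atom of $\nu$ produces no oscillation.

\begin{proposition}[Neck estimate]\label{pr:neck}
There are $\theta,\beta_0\in(0,\gamma]$ such that every $\beta$-solution with
$\beta\le\beta_0$ satisfies $\alpha_u(c,r)^p\aleq H(c,r)$ for all $c\in\Sp$ and
$r>0$, where
\[
 H(c,r)=\Big(\int\Big\langle\frac{|x-c|}r\Big\rangle^\theta\dif\nu\Big)^{p'}
 +r^\theta+\beta\int\min\Big\{1,\frac r{|x-c|}\Big\}^\theta\dif\nu .
\]
\end{proposition}
\begin{proof}
Suppose not. Then for all large $k$ there is a $\beta_k$-solution $(u_k,\nu_k)$
with $\beta_k\le1/k$ such that, with $\theta=1/k$ and after a rotation,
$\sup_r\alpha_{u_k}(c,r)^p/H(c,r)>k$. We add to $H$ a positive constant so small
that this remains true. The supremum is then finite, because
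$\alpha_{u_k}\aleq1$. Choose $r_k$ at which the ratio exceeds both $k$ and half
of the supremum. Then $r_k^{1/k}\aleq1/k$, so $r_k\to0$.

Let $\lambda_k=\alpha_{u_k}(c,r_k)$. We subtract from $u_k$ its mean on
$B(c,r_k)$, divide $u_k$ by $\lambda_k$ and $\nu_k$ by $\lambda_k^{p-1}$, and keep
the same names. This preserves \eqref{eq:stat} and \eqref{eq:nu}. Since
$H(c,Lr)\le\langle L\rangle^{-p'/k}H(c,r)$, we have for all $L>0$
\begin{gather}
 \alpha_{u_k}(c,r_k)=1,\qquad
 \alpha_{u_k}(c,Lr_k)^p\le2\langle L\rangle^{-p'/k},\label{eq:n1}\\
 \nu_k\big(A(Lr_k/4,4Lr_k)\big)\aleq k^{-1/p'}\langle L\rangle^{-1/k},\qquad
 \beta_k\int_{B(c,2r_k)}e_{\beta_k}(u_k)\le\frac2k.\label{eq:n2}
\end{gather}
Let $\psi_k(x)=\sigma_c(r_kx)$ and $v_k=u_k\circ\psi_k$, and let $\tilde\nu_k$ be
the pull-back of $\nu_k$ to $\R^n$. On bounded sets $\psi_k/r_k$ is bi-Lipschitz
with constants tending to one. By \eqref{eq:n1} and telescoping, the mean of
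$|u_k|^p$ on $B(c,2^ir_k)$ is $\aleq i^p2^{ip'/k}$ for $i\ge1$. The pairs with
$|x|\le M_0$ and $|\psi_k(y)-c|\approx2^ir_k$ have $\mu$-measure
$\le C(M_0)2^{-in}$ for large $i$. Hence, for every $M_0$,
\begin{equation}\label{eq:tail}
 \lim_{M\to\infty}\limsup_{k\to\infty}
 \iint_{|x|\le M_0,\ |y|\ge M}(1+|\delta v_k|^p)\dif\mu=0 .
\end{equation}

\step{1} \emph{Good radii.} Fix $L>0$. Let $G_k$ be the compact set of all
$\rho\in[L,2L]$ such that
\[
 \tilde\nu_k\big(\{\,||x|-\rho|<h\}\big)\le h/L\qquad\text{for all }0<h\le L/2 .
\]
By \eqref{eq:n2} and the weak-type maximal inequality,
$|[L,2L]\setminus G_k|\to0$. We claim that for every $M$ and all $k\ge k(L,M)$
\begin{equation}\label{eq:good}
 \iint_{|x|,|y|\le M}
 \Big(\frac{L|x-y|}{(|x-y|+\dist(|x|,G_k))^2}\Big)^\gamma|\delta v_k|^p\dif\mu
 \le C,
\end{equation}
with $C$ independent of $L$ and $M$.

Let $R=Lr_k$ and $\Gamma=\psi_k(\{|x|\in G_k\})$. The function
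\[
 w(x,r)=\Big(\frac{Rr}{(r+\dist(x,\Gamma))^2}\Big)^\gamma
\]
is a weight. By Lemma~\ref{la:weighted} and \eqref{eq:discrete} it suffices to
show that $\sum w(Q)b_Q^p\aleq1$.

There are boundedly many balls with $|x_Q-c|\le4r_Q$ in each generation. They
satisfy $w(Q)\aleq\langle r_Q/R\rangle^\gamma$ and
$a_Q\aleq\alpha_{u_k}(c,12r_Q)$. By \eqref{eq:n1} they contribute $\aleq1$.

We group the other balls according to $2^iR\le|x_Q-c|<2^{i+1}R$, $i\in\mathbb Z$.
In group $i$ we have $r_Q\le2^iR$, and by \eqref{eq:n2}
\[
 \sum_{Q\in\cQ_j\text{ in group }i}\nu_k(2Q)\aleq2^{|i|/k}\qquad\text{for every }j.
\]
If $|i|\ge3$, then $w(Q)\aleq2^{-\gamma|i|}(r_Q/2^iR)^\gamma$. So the sum of
$w(Q)\nu_k(2Q)^{p'}$ over these groups is $\aleq1$. If $|i|\le2$, put
$d_Q=r_Q+\dist(x_Q,\Gamma)\aleq R$. Then $\nu_k(2Q)\aleq d_Q/R$, by the
definition of $G_k$ when $d_Q\le R/8$ and by \eqref{eq:n2} otherwise. Since
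$2\gamma\le p'-1$,
\[
 w(Q)\nu_k(2Q)^{p'}
 \aleq\Big(\frac{r_Q}R\Big)^\gamma\Big(\frac{d_Q}R\Big)^{p'-1-2\gamma}\nu_k(2Q)
 \aleq\Big(\frac{r_Q}R\Big)^\gamma\nu_k(2Q).
\]
This is summable as well, and \eqref{eq:good} follows.

\step{2} \emph{The limit.} By \eqref{eq:good} with $L=1$, the sequence $v_k$ is
bounded in $W^{s-\gamma/p,p}_{loc}(\R^n)$. A subsequence converges in
$L^p_{loc}$ and almost everywhere to some $v$. By \eqref{eq:n1}, $v$ is
nonconstant and $\alpha_v(0,L)^p\le2$ for all $L$. As for \eqref{eq:tail}, the
last bound shows that the pairs with $|x|\le2L$, $|y|\ge4L$ carry energy
$\aleq1$. For the remaining pairs we use Fatou's lemma in \eqref{eq:good}, and
get
\[
 \sup_{L>0}\int_{L<|x|<2L}e(v)\dif x<\infty .
\]

Let $\kappa_k=(r_k/|\psi_k(x)-\psi_k(y)|)^{\beta_k}$. This factor tends to one
locally uniformly off the diagonal. For large $k$ it is at most
$2|x-y|^{-\beta_k}$ on bounded sets, and it is bounded in the region of
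\eqref{eq:tail}. For $\vp\in C_c^\infty(\R^n\setminus\{0\})$, \eqref{eq:nu} and
\eqref{eq:n2} give
\[
 \iint\kappa_k|\delta v_k|^{p-2}\delta v_k\cdot\delta\vp\dif\mu\to0 .
\]
By H\"older's inequality and \eqref{eq:good}, the pairs with $|x-y|<\eps$
contribute at most $C\eps^{1-s-\gamma/p'-\beta_k}$, and the exponent is positive.
Distant pairs are controlled by \eqref{eq:tail}. On the remaining set the
integrand converges in $L^1$. Thus $\cL v=0$ in $\R^n\setminus\{0\}$.

\step{3} \emph{The Pohozaev identity.} Take $L=1$, and put
$\xi_k(\rho)=|G_k\cap[\rho,\infty)|$ and $X_k=\xi_k(|x|)x$. Then $\xi_k$
converges uniformly to $\xi(\rho)=\min\{1,(2-\rho)_+\}$, and $\xi_k'\to\xi'$ in
measure. A computation gives
\begin{equation}\label{eq:SX}
 \cS X_k=|x|\xi_k'(|x|)+|y|\xi_k'(|y|)
 -n\big(\xi_k(|x|)-\xi_k(|y|)\big)\frac{|x|^2-|y|^2}{|x-y|^2}.
\end{equation}
The push-forward of $X_k$ by $\psi_k$ is uniformly Lipschitz and supported in
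$B(c,2r_k)$. So \eqref{eq:stat} and \eqref{eq:n2} yield
\[
 \iint\kappa_k|\delta v_k|^p\,\cS X_k\dif\mu\to0 .
\]
The functions $\cS X_k$ are uniformly bounded. By \eqref{eq:SX} they vanish
unless $G_k$ meets the closed interval between $|x|$ and $|y|$. In that case
$\dist(|x|,G_k)\le|x-y|$, so the weight in \eqref{eq:good} is
$\gtrsim|x-y|^{-\gamma}$. Hence the pairs with $|x-y|<\eps$ contribute at most
$C\eps^{\gamma-\beta_k}$. Using \eqref{eq:tail} again, we conclude that
$\iint|\delta v|^p\cS X\dif\mu=0$ for $X=\xi(|x|)x$.

By Lemma~\ref{la:liouville}, $v$ is constant. This contradicts Step 2.
\end{proof}

Next we count the balls on which $b_Q$ is large.

\begin{lemma}\label{la:count}
There is $C_1$ with the following property. Let $(u,\nu)$ be a $\beta$-solution
with $\beta\le\beta_0$, and call $Q$ \emph{exceptional} if
$b_Q^p<2^pC_1\beta\,\nu(4Q)$. Then for every open $U\subset\Sp$
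\[
 \sum_{\substack{4Q\subset U\\ Q\text{ not exceptional}}}b_Q^{\,p-\frac12}
 \aleq\nu(U).
\]
\end{lemma}
\begin{proof}
Let $0<\lambda\le\frac12$, $t=\lambda^{p-1}$ and
$\ell=\lceil C_2\log_2(1/\lambda)\rceil$, with $C_2$ large. Let $\mathcal F$ be
the family of non-exceptional balls with $4Q\subset U$ and
$\lambda<b_Q\le2\lambda$. These satisfy $\nu(2Q)>t$ and
$C_1\beta\nu(4Q)\le\lambda^p$. We show that
\begin{equation}\label{eq:count}
 \#\mathcal F\aleq\ell^{n+2}\,\nu(U)/t .
\end{equation}
Since $b_Q\le1$, summing over dyadic $\lambda$ then gives the lemma.

A point lies in $2Q$ for only $O(\ell)$ balls $Q\in\mathcal F$ with
$2^\ell r_Q>1$ or $2^\ell Q\not\subset U$. So there are $\aleq\ell\nu(U)/t$ such
balls, and we discard them. Let $Q\in\cQ_j$ be one of the others. Since
$\nu(2Q)>t$ and $\nu(\Sp)\le1$, there is an integer $\kappa\in[2,\ell]$ with
$\nu((\kappa+1)Q)\le2\nu(\kappa Q)$. Put $\hat Q=\kappa Q\subset U$ and
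$m_i(c)=\nu(B(c,2^{-i}))$. We claim that, for a small constant $\eta\in(0,1)$,
\begin{equation}\label{eq:branch}
 m_{j-\ell}(c)-m_{j+\ell}(c)>\eta t\qquad\text{for every }c\in\hat Q .
\end{equation}
Suppose this fails at $c$. As $2Q\subset B(c,2^\ell r_Q)$ and $\nu(2Q)>t$, the
ball $2Q$ must meet $B(c,2^{-\ell}r_Q)$. Then $B(c,2^{-\ell}r_Q)\subset4Q$ and
$8Q\subset B(c,11r_Q)$. In particular $m_{j-\ell}(c)\le2\nu(4Q)$.
Proposition~\ref{pr:neck} at $(c,11r_Q)$ gives
\[
 \lambda^p<a_Q^p\aleq(\eta t)^{p'}+2^{-\theta\ell}+\beta\nu(4Q)
 \le\big(\eta^{p'}+C_1^{-1}\big)\lambda^p+\lambda^{\theta C_2}.
\]
This is impossible if $\eta$ is small and $C_1,C_2$ are large.

Let $y_i=m_i+\eta t$. On $\hat Q$ we have $y_{j+\ell}\le3\nu(\hat Q)$, so by
\eqref{eq:branch}
\[
 \int_{\hat Q}\log\frac{y_{j-\ell}}{y_{j+\ell}}\dif\nu
 \ge\nu(\hat Q)\log\Big(1+\frac{\eta t}{3\nu(\hat Q)}\Big)\ge\frac{\eta t}6 .
\]
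Within one generation the balls $\hat Q$ have overlap $\aleq\ell^n$. At every
point the sum over generations telescopes:
\[
 \sum_j\log\frac{y_{j-\ell}}{y_{j+\ell}}
 \le2\ell\log\Big(1+\frac1{\eta t}\Big)\aleq\ell^2 .
\]
Summing over $Q$ gives \eqref{eq:count}.
\end{proof}

\begin{proposition}\label{pr:tight}
There is $q\in(n,p)$ such that every $\beta$-solution with $\beta\le\beta_0$
satisfies, for all $\lambda>0$,
\[
 \sum_{a_Q\le\lambda}a_Q^p\aleq\lambda^{p-q}+\beta+\big(E_\beta(u)-E(u)\big)^{1/2}.
\]
If $\beta=0$, then also $\sum_Qa_Q^q\aleq\nu(\Sp)$.
\end{proposition}
\begin{proof}
We extrapolate from Lemma~\ref{la:weighted}. Fix $q\in(n,p)$ with
$q\ge p-\frac12$ and $(n+2)(p-q)\le\gamma$. Let
\[
 \hat a(z)=\sup_QD(z,Q)^{-n-2}a_Q,\qquad w=(\hat a+\lambda)^{q-p},\qquad
 \Psi(t)=t^p(t+\lambda)^{q-p}.
\]
Then $w$ is a weight, $\hat a(Q)\gtrsim a_Q\ge b_Q$, and $\Psi$ is increasing and
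doubling. Since $\sum_{Q}D(Q,Q')^{-n-1}\aleq1$ for every $Q'$, we have
$\sum w(Q)\hat a(Q)^p\aleq\sum w(Q)a_Q^p$. Therefore
\[
 \sum\Psi(a_Q)\aleq\sum w(Q)\hat a(Q)^p\aleq\sum w(Q)a_Q^p
 \aleq\sum w(Q)b_Q^p\aleq\sum\Psi(b_Q).
\]
Now $\Psi(t)\le\min\{t^q,\lambda^{q-p}t^p\}$, so Lemma~\ref{la:count} yields
\begin{equation}\label{eq:Psi}
 \sum_Q\Psi(a_Q)\aleq\nu(\Sp)+\lambda^{q-p}\sum_{Q\text{ exceptional}}b_Q^p .
\end{equation}
If $\beta=0$, no ball is exceptional, and both claims follow, the second by
letting $\lambda\to0$.

Let $\beta>0$ and $\eps\in(0,1]$. The exceptional balls of one generation
contribute $\aleq\beta$, so those with $j\le4+\eps/\beta$ contribute
$\aleq\beta+\eps$. In the later generations, $x,y\in8Q$ implies
$|x-y|^{-\beta}-1\ge2^\eps-1$. For them
$\sum a_Q^p\aleq(E_\beta(u)-E(u))/\eps$. We choose
$\eps=(E_\beta(u)-E(u))^{1/2}$ and use $\Psi(t)\gtrsim\lambda^{q-p}t^p$ for
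$t\le\lambda$ in \eqref{eq:Psi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By homogeneity we may assume that $\max\{E(u),\|\cL u\|_{L^1}\}=1$. Then
$(u,|\cL u|\dif x)$ is a $0$-solution. By \eqref{eq:discrete} and
Proposition~\ref{pr:tight},
\[
 E(u)^{q/p}+[u]_{W^{n/q,q}}^q\aleq\sum a_Q^q\aleq\|\cL u\|_{L^1}\le1 .
\]
This forces $\|\cL u\|_{L^1}\approx1$, and the estimate follows.
\end{proof}

\section{Bubbling --- Proof of Theorems~\ref{th:identity}
and~\ref{th:harmonic}}\label{s:bubbling}

\begin{lemma}\label{la:identity}
Let $(u_k,\nu_k)$ be $\beta_k$-solutions with
\begin{equation}\label{eq:entropy}
 \beta_k\to0,\qquad E_{\beta_k}(u_k)-E(u_k)\to0 .
\end{equation}
Then a subsequence has a bubble decomposition satisfying \eqref{eq:identity},
with $M_k^j=M_{z_k^j}$ and $D(z_k^i,z_k^j)\to\infty$ for $i\ne j$.
\end{lemma}
\begin{proof}
We begin with a general lower bound. Let $z_k^1,\dots,z_k^J$ be any sequences
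with $D(z_k^i,z_k^j)\to\infty$ for $i\neq j$, such that
$u_k\circ M_{z_k^j}\rightharpoonup\omega_j$ modulo constants. This convergence is
strong in $L^p$, so the energy densities converge in $L^1$ away from the
diagonal. For $K$ as in (M2), the sets $M_{z_k^j}K$ are disjoint for large $k$.
Letting $K$ increase, we get
\begin{equation}\label{eq:lower}
 \liminf_kE(u_k)\ge\sum_{j\le J}E(\omega_j).
\end{equation}

Now let $Q_k^1,Q_k^2,\dots$ be the balls with the largest values of $a_Q(u_k)$,
in decreasing order. Every ball other than the first $I$ has $a_Q^p\aleq1/I$.
After a diagonal extraction, $E(u_k)$ converges, and each sequence
$D(Q_k^i,Q_k^{i'})$ is either bounded or tends to infinity. Boundedness is an
equivalence relation on the indices $i$. Choose one sequence $z_k^j$ from each
class. We may assume that $u_k\circ M_{z_k^j}\rightharpoonup\omega_j$ modulo
constants for every $j$.

Fix $I$. The pairs assigned to $Q_k^1,\dots,Q_k^I$ lie in finitely many of the
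sets $\{D(z_k^j,z_{xy})\le L\}$, with $L$ independent of $k$. By (M1), the
preimage of such a set under $M_{z_k^j}$ stays away from the diagonal. So it
carries at most $E(\omega_j)+o(1)$ of the energy. By
Proposition~\ref{pr:tight} and \eqref{eq:entropy}, all other pairs carry at most
$CI^{-(p-q)/p}+o(1)$. Letting $I\to\infty$ and using \eqref{eq:lower}, we obtain
\eqref{eq:identity}. It remains to discard the constant $\omega_j$ and to use
(M3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:identity}]
The energies are bounded by Theorem~\ref{th:main}. We divide the sequence by a
constant and apply Lemma~\ref{la:identity} with $\beta_k=0$.
\end{proof}

\begin{lemma}\label{la:limits}
Let $u_k\colon\Sp\to\cN$ be harmonic and stationary for $E_{\beta_k}$, with
bounded energies and \eqref{eq:entropy}. Then a subsequence has a finite bubble
decomposition as in Lemma~\ref{la:identity}, and the bubbles are stationary
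$W^{s,p}$-harmonic maps into $\cN$.
\end{lemma}
\begin{proof}
Lemma~\ref{la:identity} applies by Lemma~\ref{la:tension}. Since $\cN$ is
compact, no constants need to be subtracted. Fix $j$ and write $\omega=\omega_j$,
$z_k^j=(c_k,r_k)$, $M_k=M_k^j$ and $v_k=u_k\circ M_k$. We may assume that
$v_k\to\omega$ almost everywhere.

\step{1} \emph{The defect is atomic.} By (M3) we may assume that
$M_k^{-1}M_k^i$ converges almost everywhere to a point $x_i$ for each $i\ne j$.
The argument for \eqref{eq:lower}, with a continuous test function inserted,
shows that every weak limit of the measures $|\delta v_k|^p\mu$ dominates
$|\delta\omega|^p\mu$ plus atoms of mass $E(\omega_i)$ at the points $(x_i,x_i)$.
By \eqref{eq:identity} the total masses agree, so the two measures are equal.

\step{2} \emph{Removing $\beta_k$.} The maps $v_k$ satisfy the transformed
equations, in which $\mu$ carries the factor
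$\kappa_k=|M_kx-M_ky|^{-\beta_k}\ge1$. By \eqref{eq:entropy},
\[
 \iint(\kappa_k-1)|\delta v_k|^p\dif\mu\to0 .
\]
As $\omega$ is nonconstant, (M2) forces $r_k^{-\beta_k}\to1$. By (M1) we have
$\kappa_k\le(r_k|x-y|)^{-\beta_k}$, so $\iint\kappa_k|\delta\vp|^p\dif\mu$ is
bounded for smooth $\vp$. With H\"older's inequality we get
\[
 \cL v_k[\Pi(v_k)\vp]\to0 .
\]
If a smooth field $X$ vanishes near $-o$, its push-forward by $M_k$ is uniformly
Lipschitz. So \eqref{eq:stat} gives
\[
 \iint|\delta v_k|^p\cS X\dif\mu\to0 .
\]

\step{3} \emph{Outer variations.} The integrand of $\cL v_k[\Pi(v_k)\vp]$
converges in $L^1$ away from the diagonal. It is bounded by
$C|\delta v_k|^p|\vp(x)|+|\delta v_k|^{p-1}|\delta\vp|$. By Step 1,
\[
 |\cL\omega[\Pi(\omega)\vp]|\aleq\sum_{i\ne j}E(\omega_i)|\vp(x_i)| .
\]
Points have zero $W^{s,p}$-capacity. So there are smooth functions
$0\le\zeta\le1$, equal to one at the $x_i$ with $i\le I$, that tend to zero in
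$W^{s,p}$ and almost everywhere. We replace $\vp$ by $(1-\zeta)\vp$, pass to the
limit, and let $I\to\infty$. This shows that $\omega$ is harmonic.

\step{4} \emph{Inner variations.} Suppose that $X$ vanishes near $-o$ and agrees
with a Killing field near each $x_i$, $i\le I$. Then $\cS X=0$ near the
corresponding atoms, and Steps 1 and 2 give
\[
 \Big|\iint|\delta\omega|^p\cS X\dif\mu\Big|
 \aleq\|X\|_{C^1}\sum_{i>I}E(\omega_i).
\]
For a general $X$, subtract a Killing field so that $X(-o)=0$. In small balls
around $-o$ and the $x_i$, $i\le I$, interpolate to a Killing field with the same
value at the center, taking the zero field at $-o$. This increases the
$C^1$-norm only by a bounded factor. Shrinking the balls and then letting
$I\to\infty$, we find that $\omega$ is stationary.

Finally, Theorem~\ref{th:main} and Lemma~\ref{la:tension} give
$E(\omega)^{1/p}\aleq E(\omega)^{1/(p-1)}$, with a constant independent of the
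energy bound. Hence
\begin{equation}\label{eq:gap}
 E(\omega)\ge\eps_1(n,s,\cN)>0,
\end{equation}
and the decomposition is finite.
\end{proof}

To exclude necks we need decay of the energy on annuli.

\begin{proposition}\label{pr:decay}
Let $u\colon\Sp\to\cN$ be a stationary $W^{s,p}$-harmonic map with
$E(u)\le\Lambda$. Then $u$ is H\"older continuous, and
\begin{equation}\label{eq:dini}
 \sup_{c\in\Sp}\ \sum_{j\ge0}\alpha_u(c,2^{-j})^{1/2}\le C(n,s,\cN,\Lambda).
\end{equation}
\end{proposition}
\begin{proof}
We rescale as in Lemma~\ref{la:tension}, so that $(u,\nu)$ is a $0$-solution and
$\nu$ is a fixed multiple of $e(u)\dif x$. Fix $c$ and $0\le r<R\le2$.

\step{1} We claim that there is $\theta_1>0$ such that, for all $K\ge4$,
\begin{equation}\label{eq:super}
 \nu\big(A(K^3r,R/K^3)\big)\aleq\nu\big(A(r,R)\big)^{1+\theta_1}+K^{-\theta_1}.
\end{equation}
Let $U=A(r,R)$ and $h(x,\rho)=|x-c|+\rho$. The function
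\[
 w=\min\Big\{1,\frac h{K^2r},\frac R{K^2h}\Big\}^\gamma
\]
is a weight; for $r=0$ the middle term is omitted. For $x\in A(K^3r,R/K^3)$ we
have $w(z_{xy})=1$ unless $|x-y|>R/(2K^2)$. The latter pairs have $\mu$-measure
$\aleq K^{-n}$, and $u$ is bounded. By Lemma~\ref{la:weighted}, the left-hand
side of \eqref{eq:super} is therefore $\aleq K^{-n}+\sum w(Q)b_Q^p$.

The balls with $h(Q)\notin[Kr,R/K]$ have $w(Q)\le K^{-\gamma}$, so they
contribute $\aleq K^{-\gamma}$. Among the others, those with $|x_Q-c|>8r_Q$
satisfy $4Q\subset U$ and $b_Q\le\nu(U)^{1/(p-1)}$. By Lemma~\ref{la:count} they
contribute $\aleq\nu(U)^{1+1/(2p-2)}$. The remaining balls are boundedly many in
each generation. They satisfy $Kr/9\le r_Q\le R/K$ and
$a_Q\aleq\alpha_u(c,16r_Q)$. The sum of $\langle|x-c|/r_Q\rangle^\theta$ over
them is $\aleq1$ on $U$, and $\aleq K^{-\theta}$ outside $U$. By
Proposition~\ref{pr:neck} they contribute
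$\aleq(\nu(U)+K^{-\theta})^{p'}+K^{-\theta}$. This proves \eqref{eq:super}.

\step{2} We claim that there are $\eps_0,\vartheta>0$ such that
\begin{equation}\label{eq:decay}
 \nu(A(r,R))\le\eps_0\quad\Longrightarrow\quad
 \nu(A(Kr,R/K))\aleq K^{-\vartheta}\quad\text{for all }K\ge1 .
\end{equation}
Let $g(K)=\nu(A(Kr,R/K))$ and suppose that $g(K_0)\le m\le\eps_0$. Apply
\eqref{eq:super} to $A(K_0r,R/K_0)$ with $K=m^{-(1+\theta_1)/\theta_1}$. For small
$\eps_0$ this gives
\[
 g(K_0m^{-C'})\le m^{1+\theta_1/2},\qquad C'=3(1+\theta_1)/\theta_1 .
\]
Put $m_i=\eps_0^{(1+\theta_1/2)^i}$ and $K_i=\prod_{l<i}m_l^{-C'}$. By induction
$g(K_i)\le m_i$. Since $K_{i+1}\le m_i^{-C''}$ for a constant $C''$ and $g$ is
nonincreasing, \eqref{eq:decay} follows.

\step{3} Choose radii $0=R_0<R_1<\dots<R_I=2$ with $I\aleq1$ and
$\nu(A(R_{i-1},R_i))\le\eps_0$. By \eqref{eq:decay},
$\nu(A(\rho,2\rho))\aleq\sum_{i\ge1}\langle\rho/R_i\rangle^\vartheta$ for all
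$\rho>0$. Proposition~\ref{pr:neck} then gives, for some $\vartheta'>0$,
\[
 \alpha_u(c,\rho)\aleq\sum_{i=1}^I\langle\rho/R_i\rangle^{\vartheta'},
 \qquad0<\rho\le1 .
\]
This implies \eqref{eq:dini}. For a given $u$, the radius $R_1$ can be chosen
independently of $c$, because $\nu$ is absolutely continuous. So $u$ is H\"older
continuous by Campanato's criterion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:harmonic}]
Continuity is part of Proposition~\ref{pr:decay}. The argument for
\eqref{eq:gap} applies to every nonconstant stationary harmonic map. In view of
Lemma~\ref{la:limits}, it remains to prove \eqref{eq:noneck}. Let
\[
 R_k=u_k-\sum_j\omega_j\circ(M_k^j)^{-1}.
\]

We first show that $\sup_z\alpha_{R_k}(z)\to0$. Let $z_k$ be any sequence, and
pass to subsequences as needed. Suppose that $D(z_k,z_k^j)$ is bounded for some
$j$. By (M3), $R_k\circ M_k^j$ converges in $L^p$ to a constant, so
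$\alpha_{R_k}(z_k)\to0$ by (M4). Otherwise $D(z_k,z_k^j)\to\infty$ for all $j$.
Then $u_k\circ M_{z_k}$ converges in $L^p$ to a constant, since a nonconstant
limit could be added to the sum in \eqref{eq:lower}, contradicting
\eqref{eq:identity}. By (M3) each $\omega_j\circ(M_k^j)^{-1}\circ M_{z_k}$ also
converges to a constant. Again $\alpha_{R_k}(z_k)\to0$ by (M4).

Each of the finitely many terms in $R_k$ is a stationary harmonic map of bounded
energy, and so satisfies \eqref{eq:dini}. Telescoping gives
\[
 \osc R_k\aleq\sup_c\sum_j\alpha_{R_k}(c,2^{-j})
 \aleq\Big(\sup_z\alpha_{R_k}(z)\Big)^{1/2}\longrightarrow0 .
\]
By Theorem~\ref{th:main} and Lemma~\ref{la:tension}, $[R_k]_{W^{n/q,q}}$ is
bounded. Hence $E(R_k)\le(\osc R_k)^{p-q}[R_k]^q_{W^{n/q,q}}\to0$.
\end{proof}

\section{Min-max --- Proof of Theorem~\ref{th:minmax}}\label{s:minmax}

We use Struwe's monotonicity argument \cite{St88}, as Lamm \cite{L10} did for
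harmonic maps. To obtain critical points that are also stationary, we add the
inner variations as an extra variable, in the manner of Jeanjean \cite{J97}.

Let $\pi_\cN$ be the nearest point projection onto $\cN$. For $0<\beta<p-n$, let
$Y_\beta=W^{s+\beta/p,p}(\Sp,\R^N)$, with norm $\|v\|_\infty+E_\beta(v)^{1/p}$.
This is a Banach algebra that embeds compactly in $C^0$. Define $W_\beta$ like
$W=W(\mathfrak a)$, using $E_\beta$ and sweepouts that are continuous into
$Y_\beta$. Averaging over rotations close to the identity and applying
$\pi_\cN$ approximates a sweepout, uniformly in $\tau$, by sweepouts that are
continuous into $C^1$. So these suffice to compute $W$ and $W_\beta$. It follows
that $W_\beta$ is nondecreasing in $\beta$ and that $W_\beta\to W$ as
$\beta\to0$.

We have $W>0$. Indeed, if $\max_\tau E(F(\tau))$ is small, then the means of
$F(\tau)$ over the balls $B(x,r)$, $0<r\le1$, stay close to $\cN$. Their
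projections deform $F$ into a family of constant maps. Such a family factors
through the contractible set $\overline B{}^m$, so $\mathfrak a$ would be trivial.

\begin{lemma}\label{la:struwe}
If $W_\beta$ is differentiable at $\beta$, then there is $u\colon\Sp\to\cN$,
harmonic and stationary for $E_\beta$, with
\[
 E_\beta(u)=W_\beta,\qquad E_\beta(u)-E(u)\le\beta\,(W_\beta'+2).
\]
\end{lemma}
\begin{proof}
For small $h>0$ choose a sweepout $F_h$, continuous into $C^1$, with
$\max_\tau E_{\beta+h}(F_h(\tau))\le W_\beta+(W'_\beta+1)h$. Let $\mathcal K_h$ be
the set of its slices with $E_\beta\ge W_\beta-h$. The function
$\beta\mapsto E_\beta(w)$ is convex, so for $w\in\mathcal K_h$
\begin{equation}\label{eq:slope}
 \frac{E_\beta(w)-E(w)}\beta\le\frac{E_{\beta+h}(w)-E_\beta(w)}h\le W_\beta'+2 .
\end{equation}

For a vector field $X$ with small $C^1$-norm, let $\Phi_X(x)$ be the radial
projection of $x+X(x)$ to $\Sp$. For $v\in Y_\beta$ with values near $\cN$ put
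\[
 \mathcal J(v,X)=E_\beta\big(\pi_\cN(v)\circ\Phi_X^{-1}\big)
 =\iint|\delta\pi_\cN(v)|^p\,k_X\dif\mu_\beta .
\]
Here
$k_X=\det D\Phi_X(x)\det D\Phi_X(y)\,(|x-y|/|\delta\Phi_X|)^{2n+\beta}$, and
$X\mapsto k_X$ is smooth from $C^1$ to $L^\infty$. Thus $\mathcal J$ is of class
$C^1$, and $\mathcal J'$ is uniformly continuous on bounded sets.

Suppose that $\|\mathcal J'\|\ge8(W_\beta'+1)\sqrt h$ on the
$2\sqrt h$-neighborhood of $\mathcal K_h\times\{0\}$. Then the quantitative
deformation lemma \cite[Lemma 2.3]{W96} gives a deformation, supported in this
neighborhood and not increasing $\mathcal J$, that moves $\mathcal K_h\times\{0\}$
below the level $W_\beta$. It fixes the constant maps, because $W_\beta>0$. We
apply it to $(F_h(\tau),0)$ and compose with
$(v,X)\mapsto\pi_\cN(v)\circ\Phi_X^{-1}$. The result is a sweepout in
$\mathfrak a$ with $\max E_\beta<W_\beta$, which is impossible. By uniform
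continuity there are therefore $w_h\in\mathcal K_h$ with
$\mathcal J'(w_h,0)\to0$ as $h\to0$.

Along a sequence, $w_h\to u$ weakly in $Y_\beta$ and uniformly. Taylor's formula
for $\pi_\cN$ shows that $\Pi^\perp(w_h)(w_h-u)$ is a quadratic expression in
$w_h-u$, with coefficients depending smoothly on $(w_h,u)$. By the product rule
its $Y_\beta$-norm is $O(\|w_h-u\|_\infty)$. Hence
\[
 \cL_\beta w_h[w_h-u]=\cL_\beta w_h[\Pi(w_h)(w_h-u)]+o(1)\longrightarrow0 .
\]
By convexity $\limsup E_\beta(w_h)\le E_\beta(u)$, and by uniform convexity of
$L^p$ the convergence $w_h\to u$ is strong. So $E_\beta(u)=W_\beta$ and
$\mathcal J'(u,0)=0$. The latter says that $u$ is harmonic and stationary.
Finally, \eqref{eq:slope} passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:minmax}]
The function $W_\beta'$ is integrable near zero, and $1/\beta$ is not. So there
are points of differentiability $\beta_k\to0$ with $\beta_kW'_{\beta_k}\to0$. The
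maps $u_k$ given by Lemma~\ref{la:struwe} satisfy \eqref{eq:entropy}, and
$E(u_k)\to W>0$. Lemma~\ref{la:limits} and Proposition~\ref{pr:decay} complete
the proof.
\end{proof}

\appendix

\section{A Liouville theorem}

\begin{lemma}\label{la:liouville}
Let $v\colon\R^n\to\R^N$ satisfy $\sup_{L>0}\int_{L<|x|<2L}e(v)<\infty$ and
$\cL v=0$ in $\R^n\setminus\{0\}$. Then $v=A+B\log|x|$ with $A,B\in\R^N$.

Suppose in addition that $\iint|\delta v|^p\cS X\dif\mu=0$ for $X=\xi(|x|)x$,
where $\xi$ is Lipschitz, $\xi=1$ near zero and $\xi=0$ near infinity. Then
$B=0$.
\end{lemma}
\begin{proof}
We use coordinates $x=e^t\omega$ on the cylinder $Z=\R\times\{|\omega|=1\}$, with
counting measure in $\omega$ if $n=1$. Then $\mu$ has density
\[
 K=(2\cosh\tau-2\omega\cdot\omega')^{-n},\qquad\tau=t-t'.
\]
Let $Z_i=\{i\le t\le i+1\}$ and
$\|g\|_i^p=\iint_{Z_i\times Z}|\delta g|^p\dif\mu$. The norms $\|v\|_i$ and
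$\|t\|_i$ are bounded. Put
$c_0=\int|\tau|^pK\dif\tau\dif\omega\dif\omega'\in(0,\infty)$.

Integrating first in $t$ for fixed $\tau$, and using that $K$ is even in $\tau$,
we find $\cL t[\vp]=0$ for smooth $\vp$ with compact support. In the same way
$\cL t[\zeta]=c_0$ for a smooth function $\zeta(t)$ equal to $0$ near $-\infty$
and to $1$ near $+\infty$. We can thus choose $B$ so that $h=Bt$ satisfies
$\cL h[\zeta a]=\cL v[\zeta a]$ for all $a\in\R^N$. Let $g=v-h$ and
$F=|\delta v|^{p-2}\delta v-|\delta h|^{p-2}\delta h$. By density,
$\iint F\cdot\delta\vp\dif\mu=0$ for every $\vp\in W^{s,p}_{loc}(Z)$ that is
constant near each end. The two constants may be different.

Let $T\in\mathbb N$, and let $m_i$ be the mean of $g$ on $Z_i$. Define $g_T=g$ for
$|t|\le T$, $g_T=m_T+(T+1-t)_+(g-m_T)$ for $t\ge T$, and symmetrically for
$t\le-T$. We have $\|g-m_i\|_{L^p(Z_i)}+|m_i-m_{i+1}|\aleq\|g\|_i$. Hence
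$\|g_T-m_T\|_{L^p(Z_l)}\aleq\sum_{l\le l'\le T}\|g\|_{l'}$ for every $l$.
Moreover $K\aleq e^{-n|i-l|}$ on $Z_i\times Z_l$ for $|i-l|\ge2$. With the product
rule for neighboring slabs, this gives
\[
 \sum_{i\ge T}\|g_T\|_i\aleq\sum_{l\le T}e^{-s(T-l)}\|g\|_l ,
\]
and similarly at the other end. Testing with $g_T$ and using H\"older's
inequality, we obtain
\begin{equation}\label{eq:liou}
 \iint_{|t|,|t'|\le T}F\cdot\delta g\dif\mu
 \le C(v)\sum_le^{-s||l|-T|}\|g\|_l .
\end{equation}
The right-hand side is bounded and $F\cdot\delta g\ge0$, so $F\cdot\delta g$ is
integrable. For every $\eps>0$ we have
$|\delta g|^p\le C_\eps F\cdot\delta g+\eps(|\delta v|^p+|\delta h|^p)$. Therefore
$\|g\|_l\to0$ as $|l|\to\infty$. So the right-hand side of \eqref{eq:liou} tends
to zero as $T\to\infty$, and $g$ is constant.

For the second claim let $\eta(t)=\xi(e^t)$. By \eqref{eq:SX},
\[
 K\,\cS X=(\eta'(t)+\eta'(t'))K+(\eta(t)-\eta(t'))\partial_\tau K .
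\]
For fixed $\tau$, the integral of this in $t$ is $-2K-\tau\partial_\tau K$.
Integrating by parts in $\tau$, we get
\[
 \iint|\delta v|^p\cS X\dif\mu
 =|B|^p\int|\tau|^p(-2K-\tau\partial_\tau K)=(p-1)\,c_0\,|B|^p .
\]
Hence $B=0$.
\end{proof}

\section{Stationarity of continuous solutions}

\begin{proposition}\label{pr:stationary}
If $s\ge\frac12$, then every continuous $W^{s,p}$-harmonic map is stationary.
\end{proposition}
\begin{proof}
By a partition of unity it suffices to consider a field $X$ supported in a ball
$B$ with $\osc_{2B}u\le\eps$, where $\eps=\eps(n,s,\cN)$ is small. Let
$g=u\circ\Phi_t-u$. Let $m_-\le m_+$ be the two numbers $|g(x)|$, $|g(y)|$, and
put
\[
 I=\iint m_+^2|\delta u|^p\dif\mu,\qquad
 V=\iint(|\delta u|+|\delta g|)^{p-2}|\delta g|^2\dif\mu .
\]
Since $|\Pi^\perp(u)g|\aleq|g|^2$, convexity and Lemma~\ref{la:tension} give
\[
 E(u+g)-E(u)\ge cV-CI .
\]
Next we apply Lemma~\ref{la:tension} to $\vp=|g|^2(u-u(x_0))$ with $x_0\in B$. We
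have $\delta u\cdot\delta\vp\ge m_-^2|\delta u|^2-2\eps m_+|\delta g||\delta u|$
and $m_+^2\le m_-^2+2m_+|\delta g|$. Therefore
\[
 I\le C\eps I+2\iint(\eps+|\delta u|)\,m_+|\delta g||\delta u|^{p-1}\dif\mu .
\]
The pairs outside $2B\times2B$ contribute at most $C_B\|g\|_{L^2}^2$. On
$2B\times2B$ we have $|\delta u|\le\eps$. Distinguishing whether
$|\delta g|\le|\delta u|$ or not, we also have
\[
 m_+|\delta g||\delta u|^{p-1}
 \aleq m_+^2|\delta u|^p+(|\delta u|+|\delta g|)^{p-2}|\delta g|^2 .
\]
So $I\le C\eps V+C_B\|g\|_{L^2}^2$, and hence
\[
 E(u\circ\Phi_t)-E(u)\ge-C_B\|u\circ\Phi_t-u\|_{L^2}^2 .
\]
The right-hand side is $o(|t|)$. If $p\ge2$, this follows from
$\|u\circ\Phi_t-u\|_{L^p}=o(|t|^s)$. If $p<2$, then $n=1$ and
$u\in W^{1/2,2}$, and the same estimate applies in that space. Since
$t\mapsto E(u\circ\Phi_t)$ is differentiable, its derivative at zero vanishes.
\end{proof}

\section{Antisymmetry does not imply quantization}

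The following is a nonlocal counterpart of the failure of full quantization for
linear systems observed in \cite{LR14}. We recall from \cite{DMS} that
$d_{\frac12}u=\delta u/|x-y|^{1/2}$, and that the product $\Omega\cdot d_{\frac12}u$
and the $L^2$-norm of $\Omega$ are formed with the measures $\dif y/|x-y|$ and
$\dif x\dif y/|x-y|$, respectively.

\begin{proposition}\label{pr:example}
There are solutions $u_k\colon\R\to\R^5$ of \eqref{eq:system}, with antisymmetric
potentials $\Omega_k$ bounded in $L^2$, such that $E(u_k)\to2\pi^2$ and
$[u_k]_{BMO}\to0$. In particular there are no bubbles, and \eqref{eq:identity}
fails.
\end{proposition}
\begin{proof}
For $\rho\in(0,1]$ let
\[
 P_\rho=\frac\rho{x^2+\rho^2},\qquad
 b_\rho=\frac{x-i\rho}{x+i\rho}\in\R^2,\qquad
 g_\rho=\log\frac{|x+i|}{|x+i\rho|}.
\]
Here $\cL=2\pi(-\Delta)^{1/2}$. Harmonic extension gives
$|\cL b_\rho|=4\pi P_\rho$, $\cL g_\rho=2\pi(P_\rho-P_1)$ and
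$E(g_\rho)=2\pi^2\log\frac{(1+\rho)^2}{4\rho}$. Put $\lambda=|\log\rho|^{-1/2}$ and
$u=\lambda(g_\rho,b_1,b_\rho)$. As $\rho\to0$ we have $E(u)\to2\pi^2$ and
$[u]_{BMO}\aleq\lambda\to0$. Also $f=\cL u$ satisfies
$|f|\aleq\lambda(P_1+P_\rho)$.

Let $T(x)=\int\delta u\otimes\delta u\,|x-y|^{-2}\dif y$. By the change of
variables $y\mapsto b_\rho(y)$, the $2\times2$ block of $T$ belonging to $b_\rho$
is $2\pi\lambda^2P_\rho\,\mathrm{Id}$, and likewise for $b_1$. So the second
largest eigenvalue of $T$ is $\gtrsim\lambda^2(P_1+P_\rho)$. The same lower bound
then holds for all eigenvalues of $G=(\operatorname{tr}T)\mathrm{Id}-T$. Define
$\xi=G^{-1}f$ and
\[
 \Omega(x,y)=\xi(x)\otimes d_{\frac12}u(x,y)-d_{\frac12}u(x,y)\otimes\xi(x).
\]
Then $\Omega$ is antisymmetric, $\Omega\cdot d_{\frac12}u=G\xi=f$, and
\[
 \|\Omega\|_{L^2}^2=2\int_\R f\cdot G^{-1}f\dif x
 \aleq\int_\R(P_1+P_\rho)\dif x=2\pi .\qedhere
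\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{BS01} I.~Benjamini, O.~Schramm, \emph{Recurrence of distributional limits
of finite planar graphs}, Electron. J. Probab. 6 (2001).
\bibitem{CM08} T.~Colding, W.~Minicozzi, \emph{Width and finite extinction time of
Ricci flow}, Geom. Topol. 12 (2008).
\bibitem{DL15} F.~Da Lio, \emph{Compactness and bubble analysis for
$1/2$-harmonic maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015).
\bibitem{DLLR} F.~Da Lio, P.~Laurain, T.~Rivi\`ere, \emph{A Pohozaev-type formula
and quantization of horizontal half-harmonic maps}, arXiv:1607.05504.
\bibitem{DMS} F.~Da Lio, K.~Mazowiecka, A.~Schikorra, \emph{A fractional version
of Rivi\`ere's $GL(n)$-gauge}, arXiv preprint (2021).
\bibitem{DLR11} F.~Da Lio, T.~Rivi\`ere, \emph{Sub-criticality of non-local
Schr\"odinger systems with antisymmetric potentials and applications to
half-harmonic maps}, Adv. Math. 227 (2011).
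\bibitem{DML} G.~Di Matteo, T.~Lamm, \emph{Energy identities, no-neck convergence
and min-max constructions for $n$-harmonic maps}, arXiv:2612.37362.
\bibitem{DM88} R.~DiPerna, A.~Majda, \emph{Reduced Hausdorff dimension and
concentration-cancellation for two-dimensional incompressible flow}, J. Amer.
Math. Soc. 1 (1988).
\bibitem{IS94} T.~Iwaniec, C.~Sbordone, \emph{Weak minima of variational
integrals}, J. Reine Angew. Math. 454 (1994).
\bibitem{J97} L.~Jeanjean, \emph{Existence of solutions with prescribed norm for
semilinear elliptic equations}, Nonlinear Anal. 28 (1997).
\bibitem{JLZ} J.~Jost, L.~Liu, M.~Zhu, \emph{The qualitative behavior at the free
boundary for approximate harmonic maps from surfaces}, arXiv:1809.07246.
\bibitem{L10} T.~Lamm, \emph{Energy identity for approximations of harmonic maps
from surfaces}, Trans. Amer. Math. Soc. 362 (2010).
\bibitem{LP17} P.~Laurain, R.~Petrides, \emph{Regularity and quantification for
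harmonic maps with free boundary}, arXiv:1506.00926.
\bibitem{LP19} P.~Laurain, R.~Petrides, \emph{Existence of min-max free boundary
disks realizing the width of a manifold}, arXiv:1806.04665.
\bibitem{LR14} P.~Laurain, T.~Rivi\`ere, \emph{Angular energy quantization for
linear elliptic systems with antisymmetric potentials and applications}, Anal.
PDE 7 (2014).
\bibitem{LR02} F.-H.~Lin, T.~Rivi\`ere, \emph{Energy quantization for harmonic
maps}, Duke Math. J. 111 (2002).
\bibitem{LSZ} L.~Lin, A.~Sun, X.~Zhou, \emph{Min-max minimal disks with free
boundary in Riemannian manifolds}, arXiv:1806.04664.
\bibitem{MMS} D.~Martino, K.~Mazowiecka, A.~Schikorra, \emph{Existence of
nontrivial $n$-harmonic maps via min-max methods}, arXiv:2601.05700.
\bibitem{MS20} K.~Mazowiecka, A.~Schikorra, \emph{Minimal
$W^{s,\frac ns}$-harmonic maps in homotopy classes}, arXiv:2006.07138.
\bibitem{P96} T.~Parker, \emph{Bubble tree convergence for harmonic maps},
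J. Differential Geom. 44 (1996).
\bibitem{R07} T.~Rivi\`ere, \emph{Conservation laws for conformally invariant
variational problems}, Invent. Math. 168 (2007).
\bibitem{SU81} J.~Sacks, K.~Uhlenbeck, \emph{The existence of minimal immersions
of $2$-spheres}, Ann. of Math. 113 (1981).
\bibitem{S15} A.~Schikorra, \emph{Integro-differential harmonic maps into
spheres}, Comm. Partial Differential Equations 40 (2015).
\bibitem{S16} A.~Schikorra, \emph{Nonlinear commutators for the fractional
$p$-Laplacian and applications}, arXiv:1506.02380.
\bibitem{Se53} J.-P.~Serre, \emph{Cohomologie modulo $2$ des complexes
d'Eilenberg--MacLane}, Comment. Math. Helv. 27 (1953).
\bibitem{St88} M.~Struwe, \emph{The existence of surfaces of constant mean
curvature with free boundaries}, Acta Math. 160 (1988).
\bibitem{WW02} C.~Wang, S.~W.~Wei, \emph{Energy identity for $m$-harmonic maps},
Differential Integral Equations 15 (2002).
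\bibitem{W96} M.~Willem, \emph{Minimax Theorems}, Birkh\"auser, Boston, 1996.
\end{thebibliography}
\end{document}
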